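\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{rem}[definition]{Remark}
\newtheorem{question}[definition]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title{On growth of discrete approximate subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the growth of large discrete approximate subgroups in non-Hermitian simple Lie groups with property (T). In $Sp(n,1)$, $n\ge 2$, the number of elements in the ball of radius $R$ is either $O(e^{4nR})$ or comparable to $e^{(4n+2)R}R^{-N/2}$ for an integer $N\ge 0$. Every $N$ occurs, while subgroups realize only $N=0$. This answers, for these groups, a question of Kazhdan. In $SL_n(\R)$, $n\ge 3$, on the other hand, no new growth rates appear near the top of the range.
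\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected noncompact simple Lie group with trivial center, $X=G/K$ its symmetric space and $o\in X$ the point fixed by $K$. Set $|g|=d(o,go)$. A symmetric subset $\La\subset G$ containing $1$ is an {\em approximate subgroup} if $\La^2\subset F\La$ for a finite set $F$. It is {\em discrete} if it meets every compact set in a finite set. The {\em growth function} of $\La$ is
$$
\beta_\La(R)=\#\{\lambda\in\La: |\lambda|\le R\}.
$$
We let $h$ denote the exponential growth rate of the volume of balls in $X$. In rank one we scale the metric so that the curvature lies in $[-4,-1]$ and attains $-1$. Then $h=4n+2$ for $Sp(n,1)$ and $h=22$ for $F_4^{-20}$; here and below a group stands for its adjoint form.

Property (T) puts strong restrictions on the growth of discrete {\em subgroups}. Corlette \cite{Co1} proved that a discrete subgroup of $Sp(n,1)$, $n\ge2$, is either a lattice or has critical exponent at most $4n$; for $F_4^{-20}$ the bound is $16$. Leuzinger \cite{Le} and Quint \cite{Qu} found similar gaps in higher rank. Discrete approximate subgroups of finite covolume were introduced, in the noncommutative setting, by Bj\"orklund and Hartnick \cite{BH1}, and were classified in semisimple groups by Hrushovski \cite{Hr}; see Machado \cite{Ma} for general linear groups. Less is known in infinite covolume. We refer to \cite{CHT} for the large scale geometry of approximate groups and to Weaver \cite{We} for their Patterson--Sullivan theory. At the end of the introduction to \cite{Hr}, Hrushovski records a question of Kazhdan about linear groups over local fields: {\em can discrete approximate subgroups achieve growth rates which are impossible for subgroups?}

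We show that in $Sp(n,1)$ and $F_4^{-20}$ they can, and we list all the rates above Corlette's bound. Two constructions are involved.

\begin{definition}\label{def:main}
1. Let $L$ be a locally compact group and $\Ga^*<G\times L$ a lattice which projects injectively to $G$ and densely to $L$. For a compact neighborhood $C$ of $1\in L$, the projection of $\Ga^*\cap(G\times C)$ to $G$ is a {\em model set}. (Lattices in $G$ are model sets with $L=1$.)

2. Let $\rho:\Ga\to O(N)$ be a homomorphism. A map $\varphi:\Ga\to\R^N$ is a {\em quasicocycle} if
$$
D=\sup_{x,y\in\Ga}|\varphi(xy)-\varphi(x)-\rho(x)\varphi(y)|<\infty .
$$
It is {\em nondegenerate of rank $N$} if no nonzero linear functional is bounded on $\varphi(\Ga)$. The sets $\La_r=\{\ga: |\varphi(\ga)|\le r\}$, $r\ge\sqrt N+D$, are its {\em quasikernels}.
\end{definition}

\begin{theorem}\label{main}
Let $G$ be $Sp(n,1)$, $n\ge 2$, or $F_4^{-20}$, and put $h_0=4n$ or $h_0=16$ respectively. Every discrete approximate subgroup $\La\subset G$ satisfies either $\beta_\La(R)=O(e^{h_0R})$ or
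$$
\beta_\La(R)\asymp e^{hR}R^{-N/2}\qquad (R\ge 1)
$$
for an integer $N\ge 0$. Every $N\ge 0$ occurs. Subgroups realize only $N=0$.
\end{theorem}

We prove this in \S\ref{sec:end}. The integer $N$ is the rank of a quasicocycle, as the next theorem explains.

\begin{theorem}\label{thm:structure}
Suppose that $G$ has property (T) and $X$ is not Hermitian. There is $\epsilon=\epsilon(G)>0$ such that every discrete approximate subgroup $\La\subset G$ satisfies one of the following:

1. $\beta_\La(R)=O(e^{(h-\epsilon)R})$.

2. $\La$ is commensurable with a model set, and $\beta_\La(R)\asymp\vol B(o,R)$.

3. $G$ has real rank one, and $\La$ is commensurable with a quasikernel of a nondegenerate quasicocycle of rank $N\ge1$ on a lattice in $G$.

One can take $\epsilon=2$ for $Sp(n,1)$ and $\epsilon=6$ for $F_4^{-20}$.
\end{theorem}

For instance:

a. In $Sp(n,1)$ the critical exponent of a discrete approximate subgroup never lies in $(4n,4n+2)$. However, the exponent $4n+2$ no longer forces finite covolume.

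b. In $SL_n(\R)$ and $SL_n(\mathbb C)$, $n\ge 3$, a discrete approximate subgroup whose critical exponent is close to $h$ grows like a lattice.

\begin{rem}
Kazhdan's question is phrased in \cite{Hr} for $GL_n$ over local fields. We compare subgroups and approximate subgroups of one fixed simple real linear group. The positive answer concerns $Sp(n,1)$ and $F_4^{-20}$. For $SL_n$ itself we treat only the rates above the gap, where the answer is negative.
\end{rem}

The proof of Theorem \ref{thm:structure} has parallels with the approach of Fujiwara and Kapovich \cite{FK} to quasihomomorphisms. They observed that associativity confines the conjugates of the defects to a bounded set. Discreteness then turns boundedness into commutation, and what remains of the defect is a bounded cohomology class. By a theorem of Hrushovski, $\La$ comes with a quasihomomorphism to a Lie group. In our setting the discreteness is on the side of the {\em source}, and we run a commutator argument there (\S\ref{sec:cent}). The remaining class can survive only on a lattice of rank one, and this is the origin of the new growth rates.

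To compute these rates we prove a local limit estimate for {\em arbitrary} quasicocycles (Theorem \ref{thm:llt}). For kernels of homomorphisms from cocompact groups to $\Z^N$, the order $e^{hR}R^{-N/2}$ is due to Pollicott and Sharp \cite{PS}; property (T) excludes such kernels. Central limit theorems for quasimorphisms were proven by Calegari and Fujiwara \cite{CF} and by Bj\"orklund and Hartnick \cite{BH2}. They describe the values at the scale $\sqrt R$, whereas we need the scale $1$, at which the defect is visible. We are not aware of an earlier estimate at this scale for general quasimorphisms.

\section{Preliminaries}

\subsection{Definitions and notation}\label{sec:not}

We write $a\lesssim b$ for $a=O(b)$, and $a\asymp b$ if also $b\lesssim a$. Two subsets of $G$ are {\em commensurable} if each is covered by finitely many left translates of the other. In this case $\beta_\La(R)\lesssim\beta_{\La'}(R+C)$ for some $C$, so the growth estimates in our theorems depend only on the commensurability class.

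For a quasicocycle $\varphi$ we have $|\varphi(1)|\le D$ and
\begin{equation}\label{eq:diff}
\big|\varphi(x^{-1}y)-\rho(x)^{-1}(\varphi(y)-\varphi(x))\big|\le D .
\end{equation}
In particular, if $\varphi(x),\varphi(y)$ lie in the same unit cube, then $x^{-1}y$ belongs to every quasikernel. Hence all quasikernels of $\varphi$ are commensurable, and $\La_r\cup\La_r^{-1}$ is an approximate subgroup commensurable with them.

The vectors $a$ for which $\<\varphi(\cdot),a\>$ is bounded form a $\rho$-invariant subspace. Projecting $\varphi$ to its orthogonal complement, we obtain a nondegenerate quasicocycle within finite distance from $\varphi$. Restriction to a finite index subgroup preserves nondegeneracy and the commensurability class of the quasikernels.

\subsection{Quasimodels and their defects}\label{sec:qm}

\begin{definition}
A {\em quasimodel} of $\La$ consists of a subgroup $\Ga<G$, a Lie group $H$, a closed normal subgroup $A\cong\R^N$ of $H$ on which conjugation is given by a homomorphism $\rho:H\to O(N)$, and a map $f:\Ga\to H$, such that:

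(i) $f(xy)=c(x,y)f(x)f(y)$, where the {\em defect} $c$ is a bounded function $\Ga\times\Ga\to A$;

(ii) $f^{-1}(C)$ is commensurable with $\La$ for every sufficiently large compact set $C\subset H$.
\end{definition}

\begin{theorem}[Hrushovski {\cite[\S5]{Hr}}]\label{thm:Hr}
Every approximate subgroup has a quasimodel.
\end{theorem}

Set $L=H/A$. The projection $\bar f:\Ga\to L$ is a homomorphism, and we write $\rho(x)$ for $\rho(f(x))$. Computing $f(xyz)$ in two ways gives
\begin{equation}\label{eq:cocycle}
\rho(x)c(y,z)=c(xy,z)+c(x,y)-c(x,yz).
\end{equation}
This is the bounded displacement property of \cite{FK}: conjugates of defects stay in a fixed bounded set. It is the reason why $\rho$ can be taken orthogonal. Thus a defect can be moved to the front of a word without changing its size. In particular,
\begin{equation}\label{eq:comm}
f([x,y])=a\cdot[f(x),f(y)],\qquad a\in A,\quad |a|=O(1),
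\end{equation}
uniformly in $x,y$, where $[x,y]=xyx^{-1}y^{-1}$.

From now on $\La$ is discrete. We replace $\Ga$ by the (countable) subgroup generated by one of the sets in (ii), and $H$ by the preimage of the closure of $\bar f(\Ga)$. Then $\bar f(\Ga)$ is dense in $L$, and $L$ is compactly generated. We also replace $\La$ by $f^{-1}(C)\cup f^{-1}(C)^{-1}$ for a large $C$. Then $\La\subset\Ga$ is symmetric, $f(\La)$ is relatively compact and $\La^2$ is discrete. Finally, set
$$
\ga^*=(\ga,\bar f(\ga)),\qquad \Ga^*=\{\ga^*:\ga\in\Ga\}<G\times L .
$$

\subsection{Matrix coefficients}

Suppose that $G$ has property (T). By Cowling \cite{Cow}, there is $\epsilon>0$ such that $|\<\pi(g)v,v\>|\lesssim e^{-\epsilon|g|}$ for every unitary representation $\pi$ without nonzero invariant vectors and every $K$-fixed vector $v$. Kostant's description of the spherical unitary dual \cite{Ko} gives $\epsilon=2$ for $Sp(n,1)$ and $\epsilon=6$ for $F_4^{-20}$. After decreasing $\epsilon$ in higher rank, we get
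\begin{equation}\label{eq:decay}
\int_{|g|\le R}|\<\pi(g)v,v\>|\,dg\lesssim e^{(h-\epsilon)R}.
\end{equation}

\section{Rigidity of large approximate subgroups}

In this section $G$ is as in Theorem \ref{thm:structure}, and we fix a quasimodel of $\La$, normalized as in \S\ref{sec:qm}.

\subsection{Defects and centralizers}\label{sec:cent}

The next lemma resembles the centralizer argument of \cite{FK}; its proof uses the shrinking commutators of Bieberbach and Zassenhaus. A closely related statement is proven in \cite[\S6]{Hr}.

\begin{lemma}\label{lem:discrete}
If $\Ga$ is Zariski dense in $G$, then $\Ga^*$ is discrete in $G\times L$.
\end{lemma}
\proof Let $M$ be the closure of $\Ga^*$. The projection of its Lie algebra to $\mathfrak g$ is $\Ad(\Ga)$-invariant, hence equals $0$ or $\mathfrak g$. In the first case the identity component $M^0$ lies in $1\times L$. Since $\Ga^*\cap M^0$ is both trivial and dense in $M^0$, the group $M$ is discrete.

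Suppose that we are in the second case, so that the projection $M\to G$ is open. Choose a semisimple element $\ga\in\Ga\setminus\{1\}$ with $\ga^*$ so close to $1$ that
$$
\|\Ad(\ga^*)-1\|\le 1/2,\qquad \|\rho(\ga)-1\|\le 1/2 .
$$
Then $x\mapsto[\ga^*,x]$ contracts a neighborhood of $1\in G\times L$ to $1$.

Let $Z$ be the centralizer of $\ga$ in $G$ and $\mathfrak m=(\Ad\ga-1)\mathfrak g$, an invariant complement to the Lie algebra of $Z$. An element $x\notin Z$ close to $1$ has the form $\exp(Y)z$, with small $z\in Z$ and small nonzero $Y\in\mathfrak m$. Then
$$
[\ga,x]=\exp\big((\Ad\ga-1)Y+O(|Y|^2)\big),
$$
and $\Ad\ga-1$ is invertible on $\mathfrak m$. Therefore $[\ga,x]\notin Z$.

Pick $x_0\in\Ga\setminus Z$ with $x_0^*$ sufficiently close to $1$, and set $x_{k+1}=[\ga,x_k]$. By the above, $x_k^*\to1$ and $x_k\ne1$ for all $k$. Write $f(x_k)=v_kh_k$ with $v_k\in A$ and $h_k\to1$ in $H$. For $a=f(\ga)$ we have
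$$
[a,v_kh_k]=\big(\rho(a)v_k-\rho([a,h_k])v_k\big)\cdot[a,h_k].
$$
The element $[a,h_k]$ tends to $1$ and has the same image in $L$ as $h_{k+1}$. Hence \eqref{eq:comm} gives
$$
|v_{k+1}|\le(1/2+o(1))|v_k|+O(1).
$$
Thus the sequence $f(x_k)$ is bounded, and all $x_k$ lie in finitely many translates of $\La$. This is impossible, since $\La$ is discrete and $1\neq x_k\to1$. \qed

\subsection{Counting with matrix coefficients}

For discrete subgroups the following argument is standard, cf. \cite{Le,Qu}.

\begin{proposition}\label{prop:dich}
Either $\beta_\La(R)\lesssim e^{(h-\epsilon)R}$, or $\Ga$ is Zariski dense in $G$ and $\Ga^*$ is a lattice in $G\times L$.
\end{proposition}
\proof Let $M$ be the closure of $\Ga^*$. Equip $Y=(G\times L)/M$ with a quasi-invariant measure whose Radon--Nikodym cocycle $J$ is continuous, and let $\pi$ be the representation of $G$ on $L^2(Y)$. The function $\chi(\ga)=J(\ga^*,M)$ is a positive character of $\Ga$. Choose a $K$-fixed vector $v\ge0$ with $v\ge1$ on a large compact subset of $Y$, and a small neighborhood $U$ of $1\in G$ with $U^{-1}U\cap\La^2=\{1\}$. We have
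$$
\<\pi(g^{-1})v,v\>=\int_Y v(gy)v(y)J(g,y)^{1/2}dy .
$$
Let $y=wM$ with $w=(w_1,w_2)$ close to $1$. The sets $U\lambda w_1^{-1}$, $\lambda\in\La$, are disjoint and have equal Haar measure. For $g=u\lambda w_1^{-1}$ in such a set,
$$
(g,1)=(u,w_2\bar f(\lambda)^{-1})\cdot\lambda^*\cdot w^{-1},
$$
and the two outer factors lie in a fixed compact set. Hence $v(gy)\ge1$ and $J(g,y)\asymp\chi(\lambda)$. Integrating over $g$ and $y$, we obtain
$$
\int_{|g|\le R+2}\<\pi(g^{-1})v,v\>\,dg\gtrsim\sum_{\lambda\in\La,\ |\lambda|\le R}\chi(\lambda)^{1/2}\ge\beta_\La(R).
$$
The last inequality follows by pairing $\lambda$ with $\lambda^{-1}$. If $\pi$ has no nonzero invariant vectors, we are done by \eqref{eq:decay}.

Otherwise $Y$ carries a nonzero finite $G$-invariant measure. It pushes forward to $G/G_0$, where $G_0$ is the Zariski closure of $\Ga$, so $G_0=G$ by the Borel Density Theorem. By Lemma \ref{lem:discrete}, $M=\Ga^*$ is discrete. The measure lifts to a Radon measure on $G\times L$, invariant under $G$ on the left and under $\Ga^*$ on the right. The lift is the product of a Haar measure on $G$ and a measure on $L$ which is right-invariant under the dense subgroup $\bar f(\Ga)$. It is therefore a right Haar measure, and $\Ga^*$ is a lattice. \qed

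\begin{lemma}\label{lem:model}
If $A=0$ and $\Ga^*$ is a lattice, then $\beta_\La(R)\asymp\vol B(o,R)$.
\end{lemma}
\proof The upper bound holds since $\La^2$ is discrete. Take a nonzero $\psi\ge0$ in $C_c(G\times L)$ and set $v(y)=\sum_\ga\psi(y\ga^*)$. The action of $G$ on $Y$ is ergodic, as $\bar f(\Ga)$ is dense. By the Howe--Moore theorem, $\<\pi(g)v,v\>$ tends to a positive limit as $g\to\infty$. On the other hand,
$$
\int_{|g|\le R}\<\pi(g)v,v\>\,dg=\sum_{\ga}\int_{|g|\le R}\int_{G\times L}\psi(g^{-1}y)\psi(y\ga^*)\,dy\,dg .
$$
The summands are uniformly bounded. They vanish unless $|\ga|\le R+O(1)$ and $f(\ga)$ lies in a fixed compact set. The lower bound follows. \qed

\subsection{Removing the defect}

We use two results of Burger and Monod \cite{BM}. Both concern a finite-dimensional orthogonal $\Ga$-module $A$.

(BM1) Let $\Ga$ be a lattice with dense projections in a product $G_1\times G_2$ of compactly generated second countable locally compact groups. Let $A_i\subset A$ be the largest submodule on which the action extends continuously to $G_i$. Then the pull-backs of the continuous bounded cohomology groups $H^2_{cb}(G_i;A_i)$ span $H^2_b(\Ga;A)$.

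(BM2) If $\Ga$ is a lattice in a simple Lie group of real rank $\ge2$, then every quasicocycle $\Ga\to A$ is bounded.

\medskip
\noindent{\em Proof of Theorem \ref{thm:structure}.} Suppose that Part 1 fails. By Proposition \ref{prop:dich}, $\Ga^*$ is a lattice and $\Ga$ is Zariski dense, hence discrete or dense in $G$.

{\bf Case 1. Discrete case.} If $\mathcal F$ is a fundamental domain for $\Ga$ in $G$, then $\mathcal F\times L$ is one for $\Ga^*$. Thus $\Ga$ is a lattice in $G$ and $L$ is compact. It follows that $H=A\rtimes L$, and $f=(\varphi,\bar f)$ for a quasicocycle $\varphi$ whose quasikernels are commensurable with $\La$. By \S\ref{sec:not}, we may take $\varphi$ nondegenerate. If its rank is $0$, then $\La$ is commensurable with $\Ga$ and Part 2 holds. Otherwise $G$ has rank one by (BM2), and Part 3 holds.

{\bf Case 2. Dense case.} By \eqref{eq:cocycle}, the defect $c$ is a bounded $2$-cocycle. Apply (BM1) to $\Ga^*<G\times L$. Finite-dimensional orthogonal representations of $G$ are trivial, and $H^2_{cb}(G;\R)=0$ since $X$ is not Hermitian. Hence the class of $c$ is pulled back from $L$. Multiplying $f$ by a bounded $A$-valued function, which preserves the properties of a quasimodel, we can assume that
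$$
c(x,y)=\omega(\bar f(x),\bar f(y))
$$
for a continuous normalized cocycle $\omega$ on $L$. Define a new product on the space $H$ by
$$
h*h'=\omega(\bar h,\bar h')\,hh',
$$
where the bar denotes projection to $L$. This is again a Lie group, an extension of $L$ by $A$, and $f$ is a {\em homomorphism} to it. The compact sets have not changed. Thus $\La$ has a quasimodel with $A=0$. Proposition \ref{prop:dich}, applied to this quasimodel, shows that $\La$ is commensurable with a model set. Lemma \ref{lem:model} completes the proof. \qed

\section{Quasicocycles along random walks}

In this section $\Ga$ is any countable group and $\varphi:\Ga\to\R^N$ is a nondegenerate quasicocycle, $N\ge 1$. Let $\mu$ be a symmetric probability measure on $\Ga$ with generating support and $\mu(1)>0$. Let $W_n$ be the $\mu$-random walk and $\xi_n=\varphi(W_n)$.

\begin{theorem}\label{thm:llt}
Suppose that $\E|\xi_1|^p<\infty$, where $p=3$ if $\rho$ is trivial and $p=N+3$ otherwise. Then every quasikernel $\La_r$ satisfies
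$$
\Pb(W_n\in\La_r)\asymp n^{-N/2}.
$$
\end{theorem}

We will repeatedly write $W_{m+n}=ab$, where $a,b$ are independent copies of $W_m,W_n$, and use
\begin{equation}\label{eq:split}
\xi_{m+n}=\varphi(a)+\rho(a)\varphi(b)+e,\qquad |e|\le D .
\end{equation}
The point is that a block $b$ costs a single defect, however long it is.

\subsection{Moments}

\begin{lemma}\label{lem:mom}
There is a positive definite matrix $\Sigma$ commuting with $\rho(\Ga)$ such that
$$
\E\xi_n=O(1),\qquad \E\,\xi_n\otimes\xi_n=n\Sigma+O(\sqrt n),\qquad \|\xi_n\|_p\lesssim\sqrt n .
$$
\end{lemma}
\proof For a finite-dimensional orthogonal representation $\sigma$, the operator $\sigma(\mu)=\sum\mu(\ga)\sigma(\ga)$ has norm $<1$ on the orthogonal complement of the invariant vectors.

{\bf Mean.} By \eqref{eq:split}, $\E\xi_{n+1}=\rho(\mu)\E\xi_n+O(1)$. This bounds the non-invariant component of $\E\xi_n$. The invariant component of $\varphi(\ga)+\varphi(\ga^{-1})$ is bounded, so that of $\E\xi_n$ is bounded by the symmetry of $\mu$.

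{\bf Absolute moments.} By \eqref{eq:diff}, $\rho(a)^{-1}\varphi(a)=-\varphi(a^{-1})+O(1)$ has bounded mean. Hence $\E\<\varphi(a),\rho(a)\varphi(b)\>=O(1)$ and
\begin{equation}\label{eq:double}
\|\xi_{2n}\|_2=\sqrt2\,\|\xi_n\|_2+O(1).
\end{equation}
This gives $\|\xi_n\|_2\lesssim\sqrt n$ for powers of $2$, and then for all $n$ by binary expansion and \eqref{eq:split}. Suppose that the same bound is known for the moments of order less than $q$, where $3\le q\le p$. Expanding $(|\varphi(a)|+|\varphi(b)|)^q$, we get
$$
\|\xi_{m+n}\|_q\le\big(\|\xi_m\|_q^q+\|\xi_n\|_q^q\big)^{1/q}+O(\sqrt{m+n}).
$$
Take $|m-n|\le1$. Since $2^{1/q}<\sqrt2$, induction yields $\|\xi_n\|_q\lesssim\sqrt n$.

{\bf Covariance.} Set $V_n=\E\,\xi_n\otimes\xi_n$ and $T=(\rho\otimes\rho)(\mu)$. Then
$$
V_{m+n}=V_m+T^mV_n+O(\sqrt{m+n}).
$$
Taking $m=1$, we see that the non-invariant component of $V_n$ is $O(\sqrt n)$. The invariant component $V_n^0$ is additive up to $O(\sqrt{m+n})$. So the limit of $2^{-k}V^0_{2^kn}$ exists, is additive in $n$, and differs from $V_n^0$ by $O(\sqrt n)$. It has the form $n\Sigma$ with $\Sigma\ge0$ invariant.

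{\bf Positivity.} Let $\varphi_0$ be the projection of $\varphi$ to $\ker\Sigma$. It is a quasicocycle with $\|\varphi_0(W_n)\|_2\lesssim n^{1/4}$. By \eqref{eq:double} for $\varphi_0$, a single sufficiently large value of this norm would force growth of order $\sqrt n$ along a subsequence. Hence $\|\varphi_0(W_n)\|_2\le M$ for some $M\ge1$ and all $n$.

We now use Ottaviani's argument. Let $\tau$ be the first time when $|\varphi_0(W_\tau)|>6M+D$. Given $\tau=k\le n$, with probability at least $3/4$ we have $|\varphi_0(W_k^{-1}W_n)|\le2M$, and then $|\varphi_0(W_n)|>4M$. Therefore $\frac34\Pb(\tau\le n)\le\frac1{16}$, and $\tau=\infty$ with positive probability. Almost surely every $\ga\in\Ga$ has the form $W_k^{-1}W_l$. By \eqref{eq:diff}, $\varphi_0$ is bounded. Nondegeneracy gives $\ker\Sigma=0$. \qed

\subsection{Proof of Theorem \ref{thm:llt}}

{\bf Lower bound.} At least half of the law of $\xi_n$ is carried by $O(n^{N/2})$ unit cubes. By the Cauchy--Schwarz inequality, for independent copies $a,b$ of $W_n$ the points $\varphi(a),\varphi(b)$ lie in the same cube with probability $\gtrsim n^{-N/2}$. In that case $a^{-1}b\in\La_r$, and $a^{-1}b$ has the law of $W_{2n}$. Odd times follow since $\mu(1)>0$.

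{\bf Upper bound.} We use Lindeberg's replacement method with blocks of growing length. Replacing $\varphi$ by $\Sigma^{-1/2}\varphi$, assume that $\Sigma=I$. Let $g_t$ be the Gaussian density with covariance $tI$. Fix a large integer $t_0$; until the last step, the implied constants do not depend on it. Set
$$
Q(n)=\sup_z\E g_{t_0}(\xi_n-z),\qquad \|F\|_*=\int_{\R^N}\sup_{B(x,\sqrt{t_0})}|F|\,dx .
$$
The normalized indicator function of $B(0,\sqrt{t_0})$ is $\lesssim g_{t_0}$. Hence
\begin{equation}\label{eq:star}
\E|F(\xi_m-z)|\lesssim Q(m)\|F\|_* .
\end{equation}
For $t\ge t_0$, $j\le3$ and $\ell\ge0$, scaling gives
\begin{equation}\label{eq:gauss}
\Big\|\sup_{B(\cdot,\ell)}|\nabla^jg_t|\Big\|_*\lesssim t^{-j/2}(1+\ell/\sqrt t)^N .
\end{equation}

We claim that for integers $t\ge t_0$ and $s=\lceil t^{3/4}\rceil$,
\begin{equation}\label{eq:step}
\E g_t(\xi_{m+s}-z)\le\E g_{t+s}(\xi_m-z)+O\big(t^{-3/8}Q(m)\big).
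\end{equation}
Indeed, write $\xi_{m+s}-z=x+\eta+e$ as in \eqref{eq:split}, with $x=\varphi(a)-z$ and $\eta=\rho(a)\varphi(b)$. Since $\rho(a)$ is orthogonal, conditionally on $a$ the vector $\eta$ has mean $O(1)$ and second moment $sI+O(\sqrt s)$. Also $g_{t+s}(x)=\E g_t(x+\zeta)$ for a centered Gaussian vector $\zeta$ with covariance $sI$. By Taylor's formula, the conditional expectation of $g_t(x+\eta+e)$ differs from $g_{t+s}(x)$ by at most a constant times
$$
|\nabla g_t(x)|+\sqrt s\,|\nabla^2g_t(x)|+\E_b\,\mathcal R(x,\eta)+\E_\zeta\,\mathcal R(x,\zeta),
$$
where
$$
\mathcal R(x,\eta)=|\eta|^3\int_0^1|\nabla^3g_t(x+u\eta)|\,du+\sup_{B(x+\eta,D)}|\nabla g_t| .
$$
For fixed $\eta$, \eqref{eq:gauss} and translation invariance give
$$
\|\mathcal R(\cdot,\eta)\|_*\lesssim|\eta|^3t^{-3/2}+t^{-1/2}.
$$
If $\rho$ is trivial, then $\eta$ is independent of $a$. Otherwise we remove the dependence on $a$ by taking the supremum of $\mathcal R(x,\cdot)$ over the sphere of radius $|\varphi(b)|$. By \eqref{eq:gauss}, this costs a factor $O((1+|\varphi(b)|/\sqrt t)^N)$, which is absorbed by the moments of order $N+3$. In both cases, by Lemma \ref{lem:mom}, the error is bounded by $F(x)$ for a nonrandom function $F$ with
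$$
\|F\|_*\lesssim t^{-1/2}+\sqrt s/t+(s/t)^{3/2}\lesssim t^{-3/8}.
$$
Now \eqref{eq:star} proves \eqref{eq:step}.

Set $t_{j+1}=t_j+\lceil t_j^{3/4}\rceil$. An interval $[t,2t]$ contains $O(t^{1/4})$ of these numbers, so $\sum_jt_j^{-3/8}\lesssim t_0^{-1/8}$. Given $n\ge8t_0$, apply \eqref{eq:step} repeatedly, starting from $\E g_{t_0}(\xi_n-z)$ and stopping at the first $t_j\ge n/4$. Then $t_j\le n/2$ and $g_{t_j}\lesssim n^{-N/2}$. We obtain
$$
Q(n)\le Cn^{-N/2}+Ct_0^{-1/8}\max_{n/2\le m<n}Q(m),
$$
with $C$ independent of $t_0$. Choose $t_0$ so that $Ct_0^{-1/8}2^{N/2}\le1/2$. Induction on $n$ gives $Q(n)\lesssim n^{-N/2}$. The upper bound follows, since $g_{t_0}$ is bounded below on every ball. \qed

\section{Growth of quasikernels}

Throughout this section $G$ is one of the groups in Theorem \ref{main}. Thus $h\ge10$ and $\vol B(o,R)\asymp e^{hR}$ for $R\ge1$.

\begin{theorem}\label{thm:kernel}
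Let $\Ga<G$ be a lattice and $\La$ a quasikernel of a nondegenerate quasicocycle $\varphi$ of rank $N\ge1$ on $\Ga$. Then $\beta_\La(R)\asymp e^{hR}R^{-N/2}$.
\end{theorem}

By \S\ref{sec:not}, we can pass to a finite index subgroup and assume that $\Ga$ is torsion-free. If $\Ga$ is not cocompact, we can also assume that $\rho$ is trivial. Indeed, by superrigidity \cite{Co2,GS} (see \cite[\S16.4]{WM}), finite-dimensional orthogonal representations of such lattices have finite image.

\subsection{A random walk which sees the metric}

The next lemma is a variant of the Furstenberg--Lyons--Sullivan discretization \cite{LS}. The estimate in the cusps is similar to Shalom's \cite{Sh}.

\begin{lemma}\label{lem:mu}
There is a measure $\mu$ on $\Ga$ satisfying the hypotheses of Theorem \ref{thm:llt}, such that $|W_1|$ has a finite exponential moment and
$$
\sum_{n\ge1}\Pb(W_n=\ga)\asymp e^{-h|\ga|}\qquad(\ga\in\Ga).
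$$
\end{lemma}
\proof Let $(x_k)$ be the Markov chain on $X$ which jumps from $x$ to a uniform point of $B(x,1)$. Let $P$ be its transition operator and $b=\vol B(o,1)$.

{\bf The Green function.} Since $\Delta d(o,\cdot)\ge h$, the distance to $o$ has uniformly positive drift, and its increments are at most $1$. Hence the expected time which the chain started at $o$ spends in a shell $\{R\le d(o,\cdot)\le R+1\}$ is $\asymp1$. The Green function $\mathcal G$ (the sum of the densities of $x_k$, $k\ge1$) is radial, so its integral over a ball $B(x,2)$ is $\asymp e^{-hd(o,x)}$. We have $\mathcal G=b^{-1}1_{B(o,1)}+P\mathcal G$ and $\mathcal G\ge P^3\mathcal G$, and the kernel of $P^3$ is bounded below at distances $\le2$. Therefore $\mathcal G(x)\asymp e^{-hd(o,x)}$.

{\bf The measure.} Let $U$ be a ball about $o$ of diameter $<1$ with disjoint $\Ga$-translates, and start the chain uniformly in $U$. Call $k$ a {\em renewal time} if $x_{k-1}$ and $x_k$ lie in the same ball $\ga U$. At such a time $x_k$ is uniform in $\ga U$, independently of the past. Hence the elements $\ga$ recorded at successive renewal times form a random walk $W_n$ on $\Ga$. Its step distribution is
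$$
\mu(\ga)=b^{-1}\sum_{k\ge0}\<1_U,(P')^k1_{\ga U}\>,
$$
where $P'$ is obtained from $P$ by deleting the renewal steps. The kernel of $P'$ is symmetric and $\Ga$-invariant, so $\mu$ is symmetric; clearly $\mu(1)>0$. The expected number of renewals in $\ga U$ is
$$
b^{-1}\sum_{k\ge0}\<1_U,P^k1_{\ga U}\>\asymp e^{-h|\ga|}.
$$
In particular, the support of $\mu$ generates $\Ga$.

On $L^2(\Ga\backslash X)$ we have $\<P'u,u\>=\<Pu,u\>-b^{-1}\<u,1_U\>^2$. By property (T), a unit vector with $\<Pu,u\>$ close to $1$ is close to a constant. Since the kernel of $P'$ is nonnegative, it follows that $\|P'\|<1$. Thus the first renewal time $\tau$ has an exponential tail. This shows that $\mu$ is a probability measure and, as $|W_1|\le\tau+1$, that it has an exponential moment.

{\bf Moments of $\varphi$.} We have $|\varphi(\ga)|\lesssim1+\|\ga\|$, where $\|\ga\|$ is the word length. If $\Ga$ is cocompact, then $\|W_1\|\lesssim\tau$, and all moments are finite.

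Otherwise, remove from $X$ an invariant family of disjoint open horoballs missing $U$, so that $\Ga$ acts cocompactly on the complement. Set $w(x)=e^{2t}$, where $t\ge0$ is the distance from $x$ to this complement. Since the curvature is $\ge-4$, the projection to the complement expands lengths at $x$ by at most $w(x)$. Projecting the path of the chain, we get
$$
\|W_1\|\lesssim\sum_{k\ge0}w(x_k)1_{\tau>k}.
$$
The part of $\Ga\backslash X$ of depth $>t$ has volume $\lesssim e^{-ht}$, and $h>8$. So $w\in L^4(\Ga\backslash X)$. The laws of the $x_k$ on $\Ga\backslash X$ have uniformly bounded densities. By H\"older's inequality, the $k$-th summand has $L^3$-norm $\lesssim\Pb(\tau>k)^{1/12}$. Hence $\E|\xi_1|^3<\infty$, which suffices since $\rho$ is trivial. \qed

\medskip
Set $\nu(R)=e^{-hR}\beta_\La(R)$; this is a bounded function.

\begin{lemma}\label{lem:avg}
For every $\kappa>1$ and all large $R$,
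$$
\sum_{i\in\Z\cap[R,\kappa R]}\nu(i)\lesssim R^{1-N/2}.
$$
For some $\kappa$, the reverse inequality holds as well.
\end{lemma}
\proof Summing a geometric series, we see that it suffices to prove both statements for the sum of $e^{-h|\ga|}$ over all $\ga\in\La$ with $R\le|\ga|\le\kappa R$. By Lemma \ref{lem:mu}, this sum is comparable to
$$
\sum_n\Pb\big(W_n\in\La,\ R\le|W_n|\le\kappa R\big).
$$
The exponential moment and Kesten's theorem for the nonamenable group $\Ga$ give $\alpha>0$, $C$ and $\theta<1$ with
$$
\Pb(|W_n|\ge R)\le C^ne^{-\alpha R},\qquad \Pb(|W_n|\le R)\lesssim\theta^ne^{hR}.
$$
Fix a large $\kappa_0$. Up to an error which is exponentially small in $R$, only the times $R/\kappa_0\le n\le\kappa_0\kappa R$ contribute to the sum. Up to a similar error, $R\le|W_n|\le2\kappa_0^2R$ at all times $\kappa_0R\le n\le2\kappa_0R$. Both bounds now follow from Theorem \ref{thm:llt}. \qed

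\subsection{Proof of Theorem \ref{thm:kernel}}

It remains to remove the averaging. For integers $k,l\ge1$ set
$$
I(k,l)=\sum_{\ga\in\La}\vol\big(B(o,k)\cap B(\ga o,l)\big).
$$
Let $\mathcal F\subset X$ be a fundamental domain for $\Ga$. Unfolding shows that $I(k,l)$ is the integral over $y\in\mathcal F$ of the number of pairs $(a,b)\in\Ga^2$ with
$$
a^{-1}b\in\La,\qquad d(y,ao)\le k,\qquad d(y,bo)\le l .
$$
Tile $\R^N$ by unit cubes $q$. Let $u_k(y,q)$ count the elements $a$ with $d(y,ao)\le k$ and $\varphi(a)\in q$. By \eqref{eq:diff}, the above number of pairs is $\lesssim\|u_k(y,\cdot)\|_{\ell^2}\|u_l(y,\cdot)\|_{\ell^2}$, and for $k=l$ it is at least $\|u_k(y,\cdot)\|_{\ell^2}^2$. Therefore
$$
I(k,l)^2\lesssim I(k,k)I(l,l).
$$

If $|\ga|\le k+l-2$, then $B(o,k)\cap B(\ga o,l)$ contains a unit ball. By hyperbolicity, $B(o,k)\cap B(\ga o,k)$ is contained in a ball of radius $k-|\ga|/2+O(1)$; it is empty if $|\ga|>2k$. Setting $j(k)=e^{-2hk}I(k,k)$, we obtain
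\begin{align}
\nu(k+l-2)&\lesssim\sqrt{j(k)j(l)},\label{eq:a}\\
j(k)&\lesssim\sum_{i=0}^{2k}e^{-hi/2}\,\nu(2k-i).\label{eq:b}
\end{align}

{\bf Upper bound.} Let $R$ be a large integer. By \eqref{eq:b} and Lemma \ref{lem:avg},
$$
\sum_{R/4\le k\le R}j(k)\lesssim R^{1-N/2}.
$$
Average \eqref{eq:a} over all $k,l\ge R/4$ with $k+l=R+2$, and apply the Cauchy--Schwarz inequality. This gives $\nu(R)\lesssim R^{-N/2}$. By \eqref{eq:b}, we also get $j(k)\lesssim k^{-N/2}$.

{\bf Lower bound.} Let $k$ be large. Lemma \ref{lem:avg} provides an integer $i\ge2k$ with $\nu(i)\gtrsim k^{-N/2}$. Apply \eqref{eq:a} with $l=i+2-k\ge k$. Since $j(l)\lesssim k^{-N/2}$, we get $j(k)\gtrsim k^{-N/2}$.

By the upper bound, the terms of \eqref{eq:b} with $i>i_0$ contribute at most $O(e^{-hi_0/2}k^{-N/2}+e^{-hk/2})$. Hence, for a suitable constant $i_0$, there is $i\le i_0$ with $\nu(2k-i)\gtrsim k^{-N/2}$. Since $\beta_\La$ is nondecreasing, $\nu(R)\gtrsim R^{-N/2}$ for $2k\le R\le2k+2$. \qed

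\section{Growth rates of approximate subgroups}\label{sec:end}

\noindent{\em Proof of Theorem \ref{main}.} The three cases of Theorem \ref{thm:structure} give, respectively, the bound $O(e^{h_0R})$, the rate $e^{hR}$ and, by Theorem \ref{thm:kernel}, the rate $e^{hR}R^{-N/2}$ with $N\ge1$.

Let $\Ga<G$ be a cocompact lattice; it realizes $N=0$. The group $\Ga$ is nonelementary hyperbolic, so its space of homogeneous quasimorphisms is infinite-dimensional, by Epstein and Fujiwara \cite{EF}. Choose $N$ linearly independent ones. A bounded homogeneous quasimorphism vanishes, so together they form a nondegenerate quasicocycle of rank $N$ with trivial $\rho$. Then $\La_r\cup\La_r^{-1}$ is a discrete approximate subgroup with growth $e^{hR}R^{-N/2}$.

Finally, a discrete subgroup has a quasimodel with trivial $H$. By Proposition \ref{prop:dich} and Lemma \ref{lem:model}, its growth is either $O(e^{h_0R})$ or $\asymp e^{hR}$, which is Corlette's dichotomy. \qed

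\medskip
We have not treated Hermitian groups or nonarchimedean fields, and our arguments say nothing about the rates below the gap. The new rates found here differ from the old ones by polynomial factors, which suggests:

\begin{question}
Is there a simple algebraic group over a local field containing a discrete approximate subgroup whose critical exponent is not the critical exponent of any discrete subgroup?
\end{question}

\end{document}
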